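# A mismatch principle without bias: single-index models under every log-concave design

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

Genzel and Kutyniok bound the error of the generalized Lasso, for an arbitrary pair $(x,y)$, by a sampling term plus a "mismatch covariance". For non-Gaussian designs the second term can be positive even when the model is exact. For example, if $x$ is uniform on $[-1,1]^2$ and $y=\operatorname{sgn}(x_1+x_2/2)$, least squares converges to the direction $(1,4/11)$. The authors ask for "a generic strategy that does not leverage explicit knowledge of the probability distribution" of $x$.

The underlying question is whether an efficient estimator, knowing neither the link nor the design, can have an error governed by the *actual distance of the data from the model*. We answer it for all monotone links and all log-concave designs.

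**Conventions.** $C,c$ are positive absolute constants, and $\operatorname{sgn}0=-1$. The norm $|\cdot|$ is Euclidean, and the matrix norms $\|\cdot\|_1,\|\cdot\|_\infty$ are entrywise. Time counts arithmetic operations.

### 1.1 Main theorem

Let $(x,y)$ have an arbitrary law on $\mathbb R^d\times[0,1]$. For $R\ge1$, an *$R$-model* is a triple $(x',\theta,g)$ in which:

- $x'$ is a random vector, coupled with $(x,y)$, that has a log-concave density and satisfies $\mathbb E(x'_i)^2\le1$ for all $i$;
- $\theta\neq0$ and $\|\theta\|_1\le R\,\operatorname{sd}\langle\theta,x'\rangle$;
- $g$ is any nondecreasing function.

Its *mismatch* is
$$\Delta=\mathbb E\big(y-g(\langle\theta,x'\rangle)\big)^2+\mathbb P(x\ne x').$$
Let $\mathrm{OPT}_R$ be the infimum of $\Delta$ over all $R$-models.

**Theorem 1.** There is an algorithm that, given $R\ge1$ and $\varepsilon\in(0,1/4)$, uses $n=(R\log(2d)/\varepsilon)^{C}$ samples and $\operatorname{poly}(n,d)$ time. With probability at least $0.9$, it returns a vector $\hat w$ and a nondecreasing $\hat g$ with
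$$\mathbb E\big(y-\hat g(\langle\hat w,x\rangle)\big)^2\le C\cdot\mathrm{OPT}_R+\varepsilon .$$

The approximation factor is absolute. The theorem has the following consequences.

1. **Every log-concave design.** If $x$ has any log-concave density, empirical whitening gives $\mathbb Ex_i^2\le1$ and $\operatorname{Cov}x\succeq I/4$. Then $R=2\sqrt d$ covers every $\theta$. So the best monotone single-index fit can be approximated within a constant factor, plus $\varepsilon$, in time $\operatorname{poly}(d,1/\varepsilon)$.
2. **Sparsity.** For isotropic designs and $s$-sparse $\theta$, take $R=\sqrt s$. Then $\operatorname{poly}(s,\log d,1/\varepsilon)$ samples suffice.
3. **Halfspaces with arbitrary threshold.** For $y\in\{0,1\}$, thresholding $\hat g$ at $1/2$ gives a halfspace with error $O(\mathrm{OPT}_R+\varepsilon)$. Both labels and features may be contaminated.
4. **Unbounded responses.** Suppose $x=x'$ and $\mathbb E|g(\langle\theta,x\rangle)|^{2+\zeta}\le B$. Clip $y$ at $\pm(B/\varepsilon)^{1/\zeta}$ and rescale. Clipping is a contraction and moves $g(\langle\theta,x\rangle)$ by at most $\sqrt\varepsilon$ in $L^2$, so the constant-factor guarantee persists. This covers monotone Lipschitz links, including biased ReLUs.

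### 1.2 The optimal rate for the index

Theorem 1 treats all noise as adversarial. The second theorem lets random noise average out, and recovers the index at the rate of the Gaussian Lasso.

Let $x$ be centered, isotropic and log-concave, with $d\geq2$, and let $y\in[0,1]$. Let $K$ be closed and convex, let $\theta\in K$ be a unit vector, and let $g:\mathbb R\to[0,1]$ be nondecreasing. Put
$$z=\langle\theta,x\rangle,\qquad \rho=\|\mathbb E[y\mid x]-g(z)\|_{L^2},\qquad \mathcal T=\varepsilon^{-1}(K-\theta)\cap S^{d-1}.$$
With independent random signs $\sigma_i$, let $W\ge1$ satisfy
$$\mathbb E\sup_{v\in\mathcal T}\Big|N^{-1/2}\sum_{i\le N}\sigma_i\langle x_i,v\rangle\Big|\le W\quad\text{for all }N\ge W^2 .$$

**Theorem 2.** Suppose $\mathbb E[g(z)z]\ge\mu>0$ and $\varepsilon\in(0,1/2)$. Given $\mu,\varepsilon$ and $n\ge C_\mu W^2/\varepsilon^2$ samples, a polynomial-time algorithm with $O_\mu(\log(1/\varepsilon))$ projections onto $K$ returns $\hat\theta$ such that, with probability at least $0.9$,
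$$|\hat\theta-\theta|\le C_\mu(\varepsilon+\rho).$$

Unlike the mismatch covariance, $\rho$ vanishes whenever the model is correct. The following values of $W$ are admissible:

- $W=\sqrt d$, always.
- $W=C\kappa(w(\mathcal T)+1)$ for $\kappa$-sub-Gaussian $x$, by Talagrand's comparison theorem. Here $w(\mathcal T)$ is exactly the local mean width of Genzel and Kutyniok.
- $W=C\sqrt{s\log 2d}$ for $s$-sparse $\theta$ and $K=\|\theta\|_1B_1^d$, by $\mathcal T\subset2\sqrt sB_1^d$ and Bernstein's inequality.

### 1.3 Best previous results

References, and hence claims of novelty, are from memory.

**Constant-factor guarantees.**

- For isotropic log-concave designs, these were known for halfspaces *through the origin* (Awasthi–Balcan–Long, 2017) and for unbiased ReLUs (Diakonikolas–Goel–Karmalkar–Klivans–Soltanolkotabi, 2020).
- For unknown links on such designs, Zarifis–Wang–Diakonikolas–Diakonikolas (2024) need upper and lower slope bounds, and their factor depends on the ratio.
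- For general monotone Lipschitz links, Gollakota–Gopalan–Klivans–Stavropoulos (2023) obtain error of order $\sqrt{\mathrm{OPT}}$.
- For *Gaussian* designs, constant factors were known for general halfspaces (Diakonikolas–Kane–Stewart, 2018), biased ReLUs (Guo–Vijayaraghavan, 2025), and all monotone links (Wang–Zarifis–Diakonikolas–Diakonikolas, *Robustly learning monotone single-index models*, 2025).

The last group of authors posed the log-concave case as an open problem, open even for a single general halfspace or ReLU. Theorem 1 solves it, and also allows sparsity and contaminated features.

**Index estimation.** The mean-width rate was known for Gaussian designs (Plan–Vershynin, 2016) and elliptical designs (Goldstein–Minsker–Wei, 2018). Stein-type estimators need the design density (Yang–Balasubramanian–Liu, 2017). For unknown designs, Isotron-type algorithms (Kalai–Sastry, 2009) reach the rate $n^{-1/3}$ for sparse models with Lipschitz links (Dai–Song–Barber–Raskutti, 2022). Root-$n$ results such as Sherman (1993), Hristache–Juditsky–Spokoiny (2001) and Balabdaoui–Groeneboom–Hendrickx (2019) assume smoothness and fixed dimension. Theorem 2 has none of these restrictions.

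**Limitations.** The exponent in Theorem 1 is large, and the constant in Theorem 2 depends on $\mu$. Under standard hardness assumptions, the factor in Theorem 1 cannot be $1$ (Diakonikolas–Kane–Ren, 2023), and monotonicity cannot be dropped (Song–Zadik–Bruna, 2021).

### 1.4 Idea of the main proof

The points that one halfspace accepts and another rejects form a convex set. So the mistakes of a poor hypothesis form a slightly corrupted *log-concave* sample. A robust average of them is a true counterexample, and this drives an online learner (Section 3).

A second use of log-concavity shows that agreement of two projections at one quantile forces agreement at all comparable quantiles (Section 4). An arbitrary monotone link therefore reduces to $O(\log(1/\varepsilon))$ parallel halfspaces. These are few enough that we can guess how the noise is divided among them (Section 5).

## 2. Facts about log-concave laws

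Log-concave laws may be supported on affine subspaces. The first three facts are classical (Prékopa, Borell, Bobkov, Lovász–Vempala).

**(L1)** Affine images, and conditionings on convex sets, preserve log-concavity. For convex sets $A,B$, we have $P(\lambda A+(1-\lambda)B)\ge P(A)^\lambda P(B)^{1-\lambda}$.

**(L2)** A real log-concave $Z$ satisfies $\|Z\|_{L^r}\le Cr\|Z\|_{L^2}$ for $r\ge2$. If $Z$ is nonconstant, with density $f$ and distribution function $F$, then $f\le1/\operatorname{sd}Z$, and $f\circ F^{-1}$ is concave on $(0,1)$.

**(L3)** A centered isotropic log-concave density on $\mathbb R^2$ is at most $Ce^{-c|\xi|}$ at every point $\xi$, and at least $c$ when $|\xi|\le c$.

**(L4)** If $Z$ is log-concave and $\Sigma=\mathbb EZZ^\top$, then for every matrix $A$,
$$\operatorname{Var}(Z^\top AZ)\le32\operatorname{tr}(\Sigma A\Sigma A^\top).$$

Fact (L4) is not mine. I recall it, with its proof, from 2026 preprints of Chen–Klartag and of Letwin, which sharpen the thin-shell theorem of Klartag–Lehec. Because it is recent, the appendix proves it from older published results. Using Klartag's 2023 bound on the KLS constant instead would give Theorem 1 with a factor polylogarithmic in the dimension.

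## 3. Learning from corrupted mistakes

The next lemma uses the filtering method of Diakonikolas–Kamath–Kane–Li–Moitra–Stewart. Using Poincaré-type inequalities to certify moments is due to Kothari–Steinhardt, and $\ell_1$-constrained semidefinite tests appear in Balakrishnan–Du–Li–Singh.

**Lemma 3.** There is an absolute $\alpha>0$ with the following property. Let $Z\in\mathbb R^D$ be log-concave, with all coordinates having second moment at most $1$. Suppose an unknown $u^*$ satisfies
$$\|u^*\|_1\le1,\qquad \langle u^*,Z\rangle\ge0\ \text{ a.s.},\qquad \mathbb E\langle u^*,Z\rangle^2\ge\gamma^2 .$$
Take $N\ge C\gamma^{-16}\log^9(2D/\delta)$ samples from any law within total variation distance $\alpha/2$ of the law of $Z$. Given $\gamma$, a polynomial-time algorithm finds, with probability at least $1-\delta$, a convex combination $v$ of the samples with
$$\langle u^*,v\rangle\ge c\gamma,\qquad\|v\|_\infty\le3 .$$

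*Proof.* Put $\xi=\gamma^4/16$ and $\Sigma=\mathbb EZZ^\top$, and note that $\gamma\le1$. Couple the samples $z_i$ with independent copies $Z_i$ of $Z$. With probability at least $1-\delta$, both of the following hold:

- The set $G=\{i:z_i=Z_i\}$ has at least $(1-\alpha)N$ elements.
- Every empirical moment of $(Z_i)$ of degree $2$ or $4$ is within $\xi^2$ of its expectation.

For the second statement, (L2) and the Marcinkiewicz–Zygmund inequality bound each deviation in $L^r$ by $Cr^{9/2}N^{-1/2}$. Take $r\asymp\log(2D/\delta)$ and use a union bound. We work on this event.

**The algorithm.** For weights $\omega\in[0,1]^N$, let $\mathbb E_\omega$ be the normalized weighted average. Put $a_i=z_i\otimes z_i$, $\Sigma_\omega=\mathbb E_\omega zz^\top$, and
$$\mathcal M=\{M\in\mathbb R^{D^2\times D^2}:M\succeq0,\ \|M\|_1\le1\}.$$
With $|a|_M^2=a^\top Ma$, define
$$\mathcal V(M)=\mathbb E_\omega|a-\mathbb E_\omega a|_M^2,\qquad \mathcal S(M)=\langle\Sigma_\omega\otimes\Sigma_\omega,M\rangle,\qquad K_0=1300 .$$

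Start with weight $0$ on points with $\|z_i\|_\infty>\sqrt{2N}$, none of which is in $G$, and weight $1$ on the others. Maximize $\mathcal V-4K_0\mathcal S$ over $\mathcal M$ to additive accuracy $K_0\xi$. This is a semidefinite program.

If the value found is at most $4K_0\xi$, return $v=\mathbb E_\omega z$. Otherwise use the matrix $M$ found to set
$$\tau_i=|a_i-\mathbb E_\omega a|_M^2,\qquad \omega_i\leftarrow\omega_i\Big(1-\tau_i\big/\max_{j:\,\omega_j>0}\tau_j\Big),$$
and repeat. Each round sets a new weight to zero, so there are at most $N$ rounds.

**The invariant.** We show that
$$\sum_{i\in G}(1-\omega_i)\le\sum_{i\notin G}(1-\omega_i)\tag{1}$$
always holds. It holds initially. Assume it holds now. Then $G$ has weight at least $(1-2\alpha)N$, and its complement has normalized weight $\lambda\le2\alpha$.

Let $\Sigma_G=N^{-1}\sum_{i\in G}\omega_iZ_iZ_i^\top$. Then $\Sigma_G\preceq\Sigma_\omega$ and $\|\Sigma_G\|_\infty\le2$. For $A\succeq0$, (L4) gives $\mathbb E(Z^\top AZ)^2\le33\langle\Sigma,A\rangle^2$. Cauchy–Schwarz on the missing weight yields
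$$\langle\Sigma_G,A\rangle\ge\langle\Sigma,A\rangle-\xi^2\|A\|_1-\sqrt{2\alpha}\big(\sqrt{33}\,\langle\Sigma,A\rangle+\xi\|A\|_1\big).$$
For small $\alpha$, therefore,
$$\langle\Sigma,A\rangle\le2\langle\Sigma_G,A\rangle+4\xi\|A\|_1.\tag{2}$$

If $H\succeq0$ and $M\in\mathcal M$, the functional $H'\mapsto\langle H\otimes H',M\rangle$ has the form $\langle H',A\rangle$ with $A\succeq0$ and $\|A\|_1\le\|H\|_\infty$. Applying (2) in each tensor factor in turn gives
$$\langle\Sigma\otimes\Sigma,M\rangle\le4\langle\Sigma_G\otimes\Sigma_G,M\rangle+20\xi\le4\mathcal S(M)+20\xi .$$
Applying (L4) to the eigenvectors of $M$, and using the moment estimates, gives
$$N^{-1}\sum_i|Z_i\otimes Z_i-\mathbb E(Z\otimes Z)|_M^2\le32\langle\Sigma\otimes\Sigma,M\rangle+3\xi^2 .$$
So the weighted $M$-variance of $(a_i)_{i\in G}$ about their own mean $\bar a_G$ is at most $K_0(\mathcal S(M)+\xi)$. In a filtering round this is at most $\mathcal V(M)/4$.

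The centered contributions of $G$ and its complement cancel. Hence, by Cauchy–Schwarz,
$$(1-\lambda)|\bar a_G-\mathbb E_\omega a|_M^2\le\frac{\lambda}{1-\lambda}\mathcal V(M)\le\mathcal V(M)/4 .$$
Thus $G$ contributes at most half of $\sum_i\omega_i\tau_i$, and the update preserves (1).

**The output.** Let $\|u\|_1\le1$ and $\zeta=\langle u,z\rangle$. Taking $M=(u\otimes u)(u\otimes u)^\top$ at termination gives
$$\mathbb E_\omega\zeta^4\le K_1\big((\mathbb E_\omega\zeta^2)^2+\xi\big),\qquad K_1=5K_0 .\tag{3}$$
Write $\sigma^2=\mathbb E_\omega\zeta^2$.

For $u=u^*$, (2) gives $\sigma^2\ge\gamma^2/4$. Hence $\mathbb E_\omega\zeta^4\le2K_1\sigma^4$, and Hölder's inequality gives $\mathbb E_\omega|\zeta|\ge\sigma/\sqrt{2K_1}$. Since $\zeta\ge0$ on $G$,
$$\langle u^*,v\rangle\ge\big((2K_1)^{-1/2}-2\sqrt{2\alpha}\big)\sigma\ge c\gamma$$
for small $\alpha$.

For a coordinate vector $u$, split the average over $G$ and its complement. By (3), $\sigma^2\le4+\sqrt{2\alpha K_1}(\sigma^2+1)$. So $\sigma\le3$ for small $\alpha$. ∎

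**Proposition 4 (simultaneous halfspaces).** Suppose we can sample pairs $(z_j,\ell_j)\in\mathbb R^D\times\{\pm1\}$ for $j=1,\dots,k$, and are given $R$ and numbers $\eta_j\in[\eta,1]$. Suppose there are log-concave vectors $z_j'$, with coordinate second moments at most $1$, and a single $u^*$ with $\|u^*\|_1\le1$, such that for all $j$
$$\operatorname{sd}\langle u^*,z'_j\rangle\ge1/R,\qquad \mathbb P\big((z_j,\ell_j)\ne(z_j',\operatorname{sgn}\langle u^*,z_j'\rangle)\big)\le\eta_j .$$
Then $n=\operatorname{poly}(R,k,1/\eta,\log2D)$ samples and $\operatorname{poly}(n,D)$ time suffice to find, with probability at least $0.9$, a vector $u$ with
$$\mathbb P\big(\operatorname{sgn}\langle u,z_j'\rangle\ne\operatorname{sgn}\langle u^*,z_j'\rangle\big)\le C\eta_j\quad\text{for every }j .$$

*Proof.* Put $C_0=4/\alpha$. Given a current vector $u$, estimate to within $\eta$ the probabilities of the events
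$$\mathcal A_{j,b}=\{\ell_j=b,\ \operatorname{sgn}\langle u,z_j\rangle=-b\},\qquad b=\pm1.$$
If every estimate is at most $(C_0+1)\eta_j$, return $u$. It satisfies the conclusion.

Otherwise we have found an event $\mathcal A_{j,b}$ of probability $p\ge C_0\eta_j$. Its clean counterpart is
$$\mathcal A'=\{\operatorname{sgn}\langle u^*,z_j'\rangle=b,\ \operatorname{sgn}\langle u,z_j'\rangle=-b\},$$
which has probability at least $p-\eta_j\ge\eta$.

Let $Z$ be $\sqrt\eta\,bz_j'$ conditioned on $\mathcal A'$. The conditioning set is convex, so $Z$ is log-concave. Its coordinate second moments are at most $1$, and $\langle u^*,Z\rangle\ge0$. By (L2),
$$\mathbb P\big(|\langle u^*,z'_j\rangle|\le\eta/(4R)\big)\le\eta/2,$$
and so $\mathbb E\langle u^*,Z\rangle^2\ge\gamma^2:=\eta^3/(32R^2)$.

By rejection we can sample $\sqrt\eta\,bz_j$ conditioned on $\mathcal A_{j,b}$. Its law is within total variation distance $2\eta_j/p\le\alpha/2$ of the law of $Z$. Every such sample has nonpositive inner product with $u$. Lemma 3 therefore supplies $v$ with
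$$\langle u,v\rangle\le0,\qquad\langle u^*,v\rangle\ge c\gamma,\qquad\|v\|_\infty\le3 .$$

Choose the successive vectors $u_t$ by exponential weights over the $2D$ experts $\pm e_i$, with gain vectors $v_t$. The standard regret bound (Littlestone–Warmuth, Freund–Schapire) shows that after $T$ rounds without stopping,
$$c\gamma T\le\sum_{t\le T}\langle u^*-u_t,v_t\rangle\le C\sqrt{T\log2D}.$$
So the procedure stops within $C\gamma^{-2}\log2D$ rounds. Use fresh samples in each round and take a union bound. ∎

## 4. The ranks of two log-concave projections

Let $(S,T)$ be log-concave, with neither coordinate constant. The ranks $U=F_S(S)$ and $V=F_T(T)$ are uniform on $[0,1]$. Define
$$e(q)=\mathbb P(U\le q<V)=\mathbb P(V\le q<U)\le\min(q,1-q),$$
$$\Pi(a,b)=\mathbb P\big(\min(U,V)\le\min(a,b),\ \max(U,V)>\max(a,b)\big).$$

By (L1), the functions
$$\pi_+(s,t)=\mathbb P(S\le s,\,T>t),\qquad\pi_-(s,t)=\mathbb P(S>s,\,T\le t)$$
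are log-concave on $\mathbb R^2$. Fix $t=F_T^{-1}(q)$. As functions of $s$, the first increases and the second decreases, and both equal $e(q)$ at $s=F_S^{-1}(q)$. Hence for every $s$,
$$\min_\pm\pi_\pm(s,t)\le e(q)\le\max_\pm\pi_\pm(s,t).\tag{4}$$

A *block* is an interval $[\beta,2\beta]$ or $[1-2\beta,1-\beta]$ with $\beta\in\{1/4,1/8,\dots\}$.

**Lemma 5.** Let $B$ be a block of length $\beta$.

(a) For all $q,q'\in B$, we have $e(q')\le400\,e(q)$.

(b) If $\eta>0$ and $e\le\eta$ on $B$, then for $a\in B$ and $b\in(0,1)$,
$$\Pi(a,b)\le C\eta\exp\big(-c\min(|a-b|,\beta)/\eta\big).$$

*Proof.* Let $B^*$ be the $\beta/2$-neighborhood of $B$. A positive concave function on $(0,1)$ varies by a factor of at most $5$ on $B^*$. By (L2), we may rescale $T$ so that its density lies in $[1/5,1]$ on $F_T^{-1}(B^*)$. The interval $F_T^{-1}(B)$ then has length at most $5\beta$, and its $\beta/2$-neighborhood lies in $F_T^{-1}(B^*)$.

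(a) Put
$$t=F_T^{-1}(q),\quad t'=F_T^{-1}(q'),\quad t''=t+\frac{t-t'}{20},\quad\gamma=\frac{e(q')}{80}\le\frac\beta{40}.$$
The points $t'\pm20\gamma$ and $t''\pm\gamma$ all lie in $F_T^{-1}(B^*)$. Let $s'=F_S^{-1}(q')$ and $s''=F_S^{-1}(F_T(t''))$. The upper density bound gives
$$\pi_\pm(s',t'\pm20\gamma)\ge e(q')-20\gamma\ge\gamma/5 .$$
The lower density bound gives
$$\pi_\pm(s'',t''\mp\gamma)\ge|F_T(t'')-F_T(t''\mp\gamma)|\ge\gamma/5 .$$
Combine these two points with weights $1/21$ and $20/21$. For either sign the result is the same point $(\bar s,t)$, where $\bar s=(s'+20s'')/21$. By log-concavity, $\pi_\pm(\bar s,t)\ge\gamma/5$ for both signs. Now (4) gives $e(q)\ge e(q')/400$.

(b) By reflection we may assume $b\ge a$. Put $r=\min(b-a,\beta/2)$. By symmetry between $S$ and $T$, it suffices to bound $\mathbb P(U\le a,\,V>a+r)$. If $\eta>\beta/6$, the trivial bound $\eta$ is enough.

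Otherwise put $s=F_S^{-1}(a)$, $t=F_T^{-1}(a)$ and $t_1=F_T^{-1}(a-3\eta)$. Then
$$\pi_+(s,t_1)\ge3\eta,\qquad\pi_+(s,t)\le\eta,\qquad t-t_1\le15\eta .$$
Log-concavity gives $\pi_+(s,t+r)\le\eta\,3^{-r/(15\eta)}$. Since $F_T^{-1}(a+r)\ge t+r$, the claim follows. ∎

Let $Q:[0,1]\to[0,1]$ be continuous and nondecreasing, with $dQ$ supported on finitely many blocks. For an interval $I$, let $J_I$ be the length of $Q(I)$. For a block $B$ and a *scale* $h\in\{|B|,|B|/2,\dots\}$, divide $B$ into intervals $I$ of length $h$ and set
$$\mathcal E_B(h)=h\sum_IJ_I^2 .$$
Nonnegativity of the $J_I$ and Cauchy–Schwarz give
$$\mathcal E_B(h)\le4\,\mathcal E_B(h/2),\qquad h^2J_B^2/|B|\le\mathcal E_B(h)\le hJ_B^2.\tag{5}$$

**Lemma 6.** Suppose each of these blocks has a scale $h_B$ and a point $q_B\in B$ with $e(q_B)\le Ah_B$. Then
$$\mathbb E(Q(U)-Q(V))^2\le C_A\sum_B\mathcal E_B(h_B).$$

*Proof.* Constants in this proof may depend on $A$. Write $\mathcal E_B=\mathcal E_B(h_B)$. We have $|Q(U)-Q(V)|=\sum_BX_B$, where
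$$X_B=\int_B\mathbf 1\{\min(U,V)\le a<\max(U,V)\}\,dQ(a),\qquad \mathbb EX_BX_{B'}=\int_B\int_{B'}\Pi\,dQ\,dQ .$$
By Lemma 5(a), Lemma 5(b) applies on $B$ with $\eta=400Ah_B$.

Number the subintervals of $B$ consecutively. Then
$$\mathbb EX_B^2\le Ch_B\sum_{i,i'}e^{-c|i-i'|}J_{I_i}J_{I_{i'}}\le C\mathcal E_B .$$
Adjacent blocks are handled by $2X_BX_{B'}\le X_B^2+X_{B'}^2$.

Now let $B,B'$ be distinct and nonadjacent, with lengths $\beta\ge\beta'$. Put $\delta=h_B/\beta$ and $\delta'=h_{B'}/\beta'$. The blocks are at distance at least $\beta/2$. Applying Lemma 5(b) from each block gives, on $B\times B'$,
$$\Pi\le C\min(\beta\delta^4,\beta'\delta'^4)\le C(\beta\delta^4)^{1/4}(\beta'\delta'^4)^{3/4}\le C(\beta'/\beta)^{1/4}\sqrt{\beta\beta'}\,\delta\delta' .$$
By (5), $\sqrt\beta\,\delta J_B\le\sqrt{\mathcal E_B}$. Therefore
$$\mathbb EX_BX_{B'}\le C(\beta'/\beta)^{1/4}(\mathcal E_B+\mathcal E_{B'}).$$
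Each dyadic length occurs at most twice, so summing the geometric series finishes the proof. ∎

## 5. Proof of Theorem 1

Fix an $R$-model $(x',\theta,g)$ with mismatch $\Delta$, normalized so that $\|\theta\|_1=1$. It suffices to achieve error $C(\Delta+\varepsilon)$, and we may assume $\Delta\le1$. Put $T=\langle\theta,x'\rangle$ and $V=F_T(T)$.

**Step 1: replace the link by a known quantile function.** Let $L=\lceil\log_2(1/\varepsilon)\rceil$. The interval $[2^{-L},1-2^{-L}]$ consists of $m=2(L-1)$ blocks.

Compute the empirical quantiles of $y$ at the multiples of $2^{-L}$ in this interval. Interpolate linearly and extend by constants to obtain $Q$. Let $Q_y$ be the true quantile function of $y$. The $L^1$ distance between quantile functions equals the $L^1$ distance between distribution functions, and the interpolation costs at most $2^{-L}$ in $L^1$. By the Dvoretzky–Kiefer–Wolfowitz (DKW) inequality, $O(\varepsilon^{-2})$ samples give, with probability at least $0.99$,
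$$\|Q-Q_y\|_{L^2}^2\le\|Q-Q_y\|_{L^1}\le2\varepsilon .$$

The nondecreasing function $G=g\circ F_T^{-1}$ is a quantile function of $g(T)=G(V)$. The monotone coupling minimizes $L^2$ distance, so $\|G-Q_y\|_{L^2}\le\|g(T)-y\|_{L^2}$. Hence $f=Q(V)$ satisfies
$$\|y-f\|_{L^2}\le2\|y-g(T)\|_{L^2}+\sqrt{2\varepsilon}.\tag{6}$$

**Step 2: guess how the mismatch is distributed.** Let $y_B,f_B$ be $y,f$ clipped to the interval $Q(B)$, and put
$$\Delta_B=\mathbb E(y_B-f_B)^2+J_B^2\,\mathbb P(x\ne x').$$
Since $\sum_B|y_B-f_B|\le|y-f|$ and $\sum_BJ_B\le1$, (6) gives $\sum_B\Delta_B\le8\Delta+4\varepsilon$.

The algorithm guesses uniformly at random:

- a number $\Lambda\in\{\varepsilon,2\varepsilon,4\varepsilon,\dots\}\cap[0,18]$;
- positive integers $(k_B)$ with $\sum_Bk_B\le2m$, for which there are $\binom{2m}m\le4^m$ choices.

It sets $b_B=k_B\Lambda/m$. One possible guess has $\Lambda\in[8\Delta+4\varepsilon,16\Delta+8\varepsilon]$ and $k_B=\lfloor m\Delta_B/\Lambda\rfloor+1$. For that guess,
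$$b_B\ge\max(\Delta_B,\varepsilon/m),\qquad\sum_Bb_B\le C(\Delta+\varepsilon).\tag{7}$$
Assume (7) from now on.

**Step 3: choose one threshold per block.** Call $B$ *active* if $\mathcal E_B(|B|)\ge8b_B$. For active $B$, let $h_B$ be the smallest scale with $\mathcal E_B(h_B)\ge8b_B$. For inactive $B$, let $h_B=|B|$. In both cases (5) gives
$$\mathcal E_B(h_B)\le32b_B.\tag{8}$$
For active $B$, (5) and (7) also give $h_B\ge8\varepsilon/m$ and $\mathbb P(x\ne x')\le h_B/8$.

Independently in each active block, choose one of its subintervals $I$ of length $h_B$, with probability proportional to $J_I^2$. Let $a_I$ be the midpoint of $Q(I)$ and $q_I$ the midpoint of $I$. Put
$$p_I=\mathbb P\big(V\notin I,\ \operatorname{sgn}(y-a_I)\ne\operatorname{sgn}(V-q_I)\big).$$
On this event, the segment between $y_B$ and $f_B$ covers at least half of $Q(I)$. The intervals $Q(I)$ have disjoint interiors, so
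$$\sum_IJ_I^2p_I\le4\,\mathbb E(y_B-f_B)^2\le4b_B\le\frac{h_B}2\sum_IJ_I^2 .$$
By Markov's inequality, the chosen interval has $p_I\le h_B$ with probability at least $1/2$. This happens in all active blocks with probability at least $2^{-m}$. Assume it does.

For the chosen interval write $a_B=a_I$, $q_B=q_I$ and $t_B=F_T^{-1}(q_B)$. Since $\mathbb P(V\in I)=h_B$,
$$\mathbb P\big(x\ne x'\ \text{ or }\ \operatorname{sgn}(y-a_B)\ne\operatorname{sgn}(T-t_B)\big)\le3h_B.\tag{9}$$

**Step 4: learn these halfspaces together.** For the active blocks, apply Proposition 4 in $\mathbb R^{d+m}$ with
$$z_B=(x,-e_B),\quad z_B'=(x',-e_B),\quad\ell_B=\operatorname{sgn}(y-a_B),\quad\eta_B=3h_B,$$
where $e_B$ is the coordinate vector indexed by $B$. Take $u^*$ to be $(\theta,(t_B)_B)$ normalized in $\ell_1$, with $t_B=0$ for inactive blocks.

Since $\mathbb ET^2\le1$, Chebyshev's inequality gives $|t_B|\le\sqrt{2/\varepsilon}$. With (9), this shows that the hypotheses hold with $R(1+m\sqrt{2/\varepsilon})$ in place of $R$. We obtain $w$ and $(s_B)$ such that, for every active $B$,
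$$\mathbb P\big(\operatorname{sgn}(\langle w,x'\rangle-s_B)\ne\operatorname{sgn}(T-t_B)\big)\le Ch_B.\tag{10}$$

If $w\ne0$, apply Section 4 to $S=\langle w,x'\rangle$ and $T$. By (4) and (10), $e(q_B)\le Ch_B$. If $w=0$, then (10) forces $\min(q_B,1-q_B)\le Ch_B$, and we replace $w$ by any nonzero vector to get the same conclusion. On an inactive block, $e\le2|B|=2h_B$ automatically.

Lemma 6, (7) and (8) now give $\mathbb E(Q(U)-f)^2\le C(\Delta+\varepsilon)$. Combine this with (6) and $\mathbb P(x\ne x')\le\Delta$. The nondecreasing function $\tilde g=Q\circ F_S$ then satisfies
$$\mathbb E\big(y-\tilde g(\langle w,x\rangle)\big)^2\le C(\Delta+\varepsilon).\tag{11}$$

**Step 5: repeat and select.** One trial of Steps 2–4 succeeds with probability at least $c\,8^{-m}/L\ge\varepsilon^{C}$. Run $\varepsilon^{-C'}$ independent trials, aborting any that exceeds the time or sample bound of Proposition 4. With probability at least $0.99$, some candidate $w$ satisfies (11).

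On a fresh sample, minimize the empirical squared loss over the candidates $w$ and all nondecreasing links with values in $[0,1]$. For each candidate this is isotonic regression. These links lie in the closed convex hull of threshold functions, so their Rademacher complexity on $N$ points is $O(N^{-1/2})$. By contraction, bounded differences and a union bound, $O(\varepsilon^{-2}\log(1/\varepsilon))$ samples estimate all the losses to within $\varepsilon$ with probability at least $0.99$.

The selected pair has error $C(\Delta+\varepsilon)$. Choosing $\Delta\le\mathrm{OPT}_R+\varepsilon$ and rescaling $\varepsilon$ completes the proof. ∎

## 6. Proof of Theorem 2

In this section constants may depend on $\mu$. We compare only observations whose current index values are close. Such pairwise differences go back to Powell–Stock–Stoker and Honoré–Powell.

For a unit vector $w$ and $h\in(0,1]$, let
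$$A_j=\{jh\le\langle w,x\rangle<(j+1)h\},\qquad p_j=\mathbb P(A_j)\le h,\qquad\bar x_j=\mathbb E[x\mid A_j].$$
Write $j(x)$ for the index of the slab containing $x$. With an independent copy $(\tilde x,\tilde y)$, define
$$F(w)=\frac1h\mathbb E\big[\mathbf 1_{j(x)=j(\tilde x)}(y-\tilde y)x\big]=\sum_j\frac{p_j}h\,\mathbb E\big[y(x-\bar x_j)\mathbf 1_{A_j}\big].$$
Let $F_g$ and $F_t$ be this expression with $y$ replaced by $g(z)$ and by $\mathbf 1_{z>t}$, respectively. Then $F_g=\int F_t\,dg(t)$, and Cauchy–Schwarz gives $|F-F_g|\le\rho$.

By (L3), for every unit vector $v$ and $r\ge0$,
$$\mathbb P(A_j,\ |\langle v,x\rangle|\ge r)\le Che^{-cr}.\tag{12}$$

**Lemma 7.** If $\langle w,\theta\rangle\ge0$ and $\delta=|w-\theta|$, then
$$|F_g(w)|\le C(\delta+h),\qquad|\langle F_g(w),w\rangle|\le Ch(\delta+h),\qquad\langle F_g(w),\theta\rangle\ge c\delta^2-Ch^2 .$$

*Proof.* In the $j$-th term of $F_t$ we may subtract the constant $\mathbf 1_{jh>t}$ from $\mathbf 1_{z>t}$. Let $\pi_j$ be the probability that $A_j$ occurs and these indicators differ. That event implies $|jh-t|\le h+|\langle\theta-w,x\rangle|$, so (12) gives
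$$\pi_j\le Ch\exp\big(-c|jh-t|/(\delta+h)\big).$$
By (12) again, $\mathbb E[\langle v,x-\bar x_j\rangle^2\mathbf 1_{A_j}]\le Ch$ for unit $v$. Therefore
$$|F_t|\le\sum_j\sqrt{Ch\pi_j}\le C(\delta+h),\qquad|\langle F_t,w\rangle|\le h\sum_j\pi_j\le Ch(\delta+h).$$
Integrating against $dg$, which has mass at most $1$, proves the first two bounds.

For the third, symmetry gives
$$\langle F_t,\theta\rangle=h^{-1}\mathbb E\big[\mathbf 1_{j(x)=j(\tilde x)}\mathbf 1_{z>t\ge\tilde z}\,(z-\tilde z)\big]\ge0.\tag{13}$$
Call $t$ *central* if both $\mathbb P(z>t)$ and $\mathbb P(z\le t)$ are at least $\mu^2/4$. We always have $\mathbb E[z\mathbf 1_{z>t}]\le1$, and for noncentral $t$ this quantity is at most $\mu/2$. Its integral against $dg$ is at least $\mu$, so the central thresholds have $dg$-mass at least $\mu/2$. It remains to prove the bound for a central $t$. By reflection, take $t\ge0$.

Write $\theta=w\cos\phi+w^\perp\sin\phi$ with $\phi\in[0,\pi/2]$, so that $\delta\le\sqrt2\sin\phi$. Consider the marginal of $x$ on the plane spanned by $w,w^\perp$. Since $\mathbb P(z>t+\mu^2/8)\ge\mu^2/8$, some point of norm at most $C$ in this half-plane has density at least $c$. By log-concavity, the density is at least $c$ on the convex hull of that point and the disc in (L3). This hull contains a square of half-side $r\ge c$, centered on the line $z=t$, with sides parallel to $w,w^\perp$.

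Suppose $h\le r\sin\phi/8$. Then at least $r\sin\phi/(4h)$ slabs have their whole $w$-range within $r\sin\phi/4$ of the center of the square. In each such slab, the top quarter of the square has mass at least $ch$ and satisfies $z\ge t+r\sin\phi/4$. The bottom quarter has mass at least $ch$ and satisfies $z\le t-r\sin\phi/4$. So (13) is at least $c\sin^2\phi$.

If instead $h>r\sin\phi/8$, then $\delta\le Ch$, and nonnegativity in (13) suffices. ∎

**Contraction.** Let $|w-\theta|<1$, where $w$ is no longer assumed to be a unit vector. Put $r=|w|\in(0,2)$, $\bar w=w/r$ and $\delta=|\bar w-\theta|\le\sqrt2$. Lemma 7 gives a constant $a\in(0,1]$ with
$$\langle F_g(\bar w),\theta-w\rangle\ge a\delta^2-Ch^2 .$$
We also have $\delta\le2|w-\theta|$, $|w-\theta|^2=(1-r)^2+r\delta^2$, and
$$\langle\bar w-w,\theta-w\rangle=(1-r)(1-r-\delta^2/2)\ge\tfrac12(1-r)^2-\tfrac14\delta^2 .$$
So the vector $H=F_g(\bar w)+a(\bar w-w)$ satisfies
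$$\langle H,\theta-w\rangle\ge\tfrac a4|w-\theta|^2-Ch^2,\qquad|H|\le C(|w-\theta|+h).$$
Expanding the square, we find constants $\tau\in(0,1)$ and $c_0\in(0,\mu^2/2]$ such that
$$|w+\tau H-\theta|\le(1-c_0)|w-\theta|+Ch.\tag{14}$$

**Sampling.** Take two independent batches of size $N\ge W^2$, put $h=N^{-1/2}$, and let
$$\hat F=\frac1{N^2h}\sum_{i,i'}\mathbf 1_{j(x_i)=j(\tilde x_{i'})}(y_i-\tilde y_{i'})x_i .$$
Given the second batch, this is an average of i.i.d. vectors $\chi_ix_i$ with $|\chi_i|\le\max_j\hat p_j/h$, where $\hat p_j$ are that batch's slab frequencies. By DKW, $\mathbb E\max_j\hat p_j/h\le C$. Symmetrization and contraction therefore bound the expected fluctuation about the conditional mean, uniformly over $\mathcal T$, by $CW/\sqrt N$.

The conditional mean is itself an average of $N$ i.i.d. vectors with mean $F$. By (12), these have norm at most $C$. Hence
$$\mathbb E\sup_{v\in\mathcal T}|\langle\hat F-F,v\rangle|\le CW/\sqrt N.\tag{15}$$

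**The algorithm.** Let $k_0$ be the least integer with $(1-c_0)^{k_0}\le\varepsilon$. In round $k\le k_0$, use fresh batches of size $N_k=\lfloor\frac{c_0n}2(1-c_0)^{k_0-k}\rfloor$. These use at most $n$ samples in total, and $N_k\ge W^2$. With $P_K$ the projection onto $K$, set
$$w_1=P_K\Big(\frac\mu{N_1}\sum_iy_ix_i\Big),\qquad w_k=P_K\Big(w_{k-1}+\tau\big[\hat F(\bar w_{k-1})+a(\bar w_{k-1}-w_{k-1})\big]\Big).$$
Return $\hat\theta=\bar w_{k_0}$. The normalization of $0$ is taken to be any unit vector.

**Analysis.** If $w^+=P_K(v)$, then $|w^+-\theta|^2\le\langle v-\theta,w^+-\theta\rangle$. If moreover $|w^+-\theta|\ge\varepsilon$, then by convexity the direction of $w^+-\theta$ lies in $\mathcal T$.

Put $r_k=|w_k-\theta|$ and $r_0=1$. Whenever $r_{k-1}<1$, (14) and (15) give
$$r_k\le\max\{\varepsilon,\ (1-c_0)r_{k-1}+\rho+\xi_k\},\qquad\xi_k\ge0,\quad\mathbb E\xi_k\le CW/\sqrt{N_k}.\tag{16}$$
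The same holds for $k=1$, because $|\mu\,\mathbb E[g(z)x]-\theta|^2\le1-\mu^2$.

Summing geometric series gives
$$\mathbb E\sum_k\xi_k\le\frac{CW}{\sqrt{n\varepsilon}},\qquad\mathbb E\sum_k(1-c_0)^{k_0-k}\xi_k\le\frac{CW}{\sqrt n}.$$
By Markov's inequality and the assumption on $n$, with probability at least $0.9$ the first sum is below $c_0/2$ and the second is below $\varepsilon$.

If $\rho\le c_0/2$, induction in (16) gives $r_k<1$ for all $k\ge1$. Iterating (16) for $(r_k-\varepsilon)_+$ then gives $r_{k_0}\le3\varepsilon+\rho/c_0$, and normalization at most doubles this error. If $\rho>c_0/2$, the claim follows from $|\hat\theta-\theta|\le2$. ∎

## Appendix. Proof of (L4)

This argument is credited in Section 2. We first show that a centered log-concave $Z\in\mathbb R^D$ with covariance $\Gamma$ satisfies
$$\operatorname{Var}|Z|^2\le8\|\Gamma\|_{\mathrm{HS}}^2.\tag{17}$$
Convolve with a small Gaussian, condition on a large ball, and recenter. Fourth moments converge under this approximation. So we may assume that $Z$ has density $e^{-\varphi}$ on a ball, with $\varphi$ smooth and convex on $\mathbb R^D$.

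We use three published results.

- **Moment measures** (Berman–Berndtsson; Cordero-Erausquin–Klartag; Klartag, *Logarithmically-concave moment measures I*, Theorem 1). Under these assumptions there is a smooth convex $\psi$ on $\mathbb R^D$ such that $\nu=e^{-\psi}dx$ is a probability measure and $\nabla\psi$ is a diffeomorphism onto the ball that pushes $\nu$ to the law of $Z$. The Hessian $H=\nabla^2\psi$ is positive definite and bounded.
- **Brascamp–Lieb.** $\operatorname{Var}_\nu u\le\int|\nabla u|_*^2\,d\nu$, where $|v|_*^2=v^\top H^{-1}v$.
- **The $H^{-1}$ inequality** (Barthe–Klartag, *Spectral gaps, symmetries and log-concave perturbations*). If $f$ is smooth, $f$ and $\nabla f$ are square integrable, and $\mathbb E\nabla f(Z)=0$, then $\operatorname{Var}f(Z)\le\sum_i\|\partial_if\|_{-1}^2$. Here $\|v\|_{-1}=\sup\{\mathbb E[vu]:\mathbb E|\nabla u|^2\le1\}$.

Change of variables gives $\log\det H=-\psi+\varphi(\nabla\psi)$. Differentiating once shows that
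$$Lu:=e^\psi\operatorname{div}(e^{-\psi}H^{-1}\nabla u)=\operatorname{tr}(H^{-1}\nabla^2u)-\langle\nabla\varphi(\nabla\psi),\nabla u\rangle .$$
Differentiating twice gives
$$LH=-H+H\,\nabla^2\varphi(\nabla\psi)\,H+P,\qquad P_{kl}=\operatorname{tr}(H^{-1}\partial_kH\,H^{-1}\partial_lH).$$

Put $\Phi=\|H\|_{\mathrm{HS}}^2$ and $\mathcal D=\sum_{k,l}|\nabla\psi_{kl}|_*^2$. At a given point, rotate coordinates so that $H=\operatorname{diag}(\lambda_i)$. The symmetry of third derivatives gives
$$\operatorname{tr}(HP)=\sum_{i,j,k}\frac{\psi_{ijk}^2}{\lambda_i}\cdot\frac12\Big(\frac{\lambda_k}{\lambda_j}+\frac{\lambda_j}{\lambda_k}\Big)\ge\sum_{i,j,k}\frac{\psi_{ijk}^2}{\lambda_i}=\mathcal D .$$
Since $\varphi$ is convex,
$$\tfrac12L\Phi=\operatorname{tr}(H\,LH)+\mathcal D\ge2\mathcal D-\Phi.\tag{18}$$

To integrate (18), use the compactly supported cutoffs $\chi_r=(1-\psi/r)_+$, which tend boundedly to $1$. The function $L\psi=D-\langle\nabla\varphi(\nabla\psi),\nabla\psi\rangle$ is bounded, so
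$$\int|\nabla\chi_r|_*^2\,d\nu=r^{-1}\int\chi_rL\psi\,d\nu=O(1/r).$$
Multiply (18) by $\chi_r^2$ and integrate by parts. Since $\Phi$ is bounded and $|\nabla\Phi|_*\le2\sqrt{\Phi\mathcal D}$,
$$2\int\chi_r^2\mathcal D\,d\nu\le\int\chi_r^2\Phi\,d\nu+O(r^{-1/2})\Big(\int\chi_r^2\mathcal D\,d\nu\Big)^{1/2}.$$
Letting $r\to\infty$ gives $2\int\mathcal D\,d\nu\le\int\Phi\,d\nu$.

For $u$ smooth on the closed ball, integration by parts gives
$$\mathbb E[Z_iu(Z)]=\int\sum_j\psi_{ij}\,(\partial_ju)(\nabla\psi)\,d\nu.\tag{19}$$
In particular $\int H\,d\nu=\Gamma$. Applying Brascamp–Lieb to each entry of $H$ yields
$$\int\Phi\,d\nu-\|\Gamma\|_{\mathrm{HS}}^2\le\int\mathcal D\,d\nu\le\tfrac12\int\Phi\,d\nu .$$
Hence $\int\Phi\,d\nu\le2\|\Gamma\|^2_{\mathrm{HS}}$. Smooth functions are dense in the Sobolev space of the ball, so (19) gives $\sum_i\|Z_i\|_{-1}^2\le\int\Phi\,d\nu$. The $H^{-1}$ inequality for $f(z)=|z|^2$ now proves (17).

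To deduce (L4), we may take $A$ symmetric, since symmetrizing leaves the left side unchanged and does not increase the right side. Write $Z=b+X$ with $X$ centered, of covariance $\Gamma$. Split $\Gamma^{1/2}A\Gamma^{1/2}$ into its positive and negative parts, and apply (17) to the two corresponding linear images of $X$. This gives $\operatorname{Var}(X^\top AX)\le16\operatorname{tr}(\Gamma A\Gamma A)$. Since $\Sigma=\Gamma+bb^\top$,
$$\operatorname{Var}(Z^\top AZ)\le32\operatorname{tr}(\Gamma A\Gamma A)+8\,b^\top A\Gamma Ab\le32\operatorname{tr}(\Sigma A\Sigma A).\qquad∎$$
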